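\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newenvironment{pf}{\par\medskip\noindent\textbf{Proof :}\ }{\hfill$\square$\par\medskip}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cX}{\mathcal X}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cA}{\mathcal A}
\newcommand{\cJ}{\mathcal J}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{\textbf{A gap-opening theorem to prove generic Cantor spectrum for limit-periodic solids in every dimension}}
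\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Gap-labeling restricts the values of the integrated density of states on spectral gaps, but it does not say that gaps exist. We prove that, in any dimension $d\geq2$, any given energy can be removed from the spectrum of any smooth periodic Schr\"odinger operator by a periodic potential which is arbitrarily small in $C^\infty$. It follows that a generic limit-periodic Schr\"odinger operator on $\RR^d$ has Cantor spectrum, and that the labels of its gaps are dense in $(0,\infty)$. In particular, the Bethe--Sommerfeld property fails generically. The proof builds a lattice of resonators inside the medium and uses it to imitate walls that a weak potential cannot produce directly.
\end{abstract}

\tableofcontents

\section{Introduction}

Since the discovery of quasicrystals \cite{She}, one has wanted to know which energies are forbidden to an electron in an aperiodic solid. These energies form the gaps in the spectrum of
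$$H_V=-\Delta+V\qquad\text{on }L^2(\RR^d).$$
Bellissard labeled each gap by the value which the integrated density of states takes on it. He showed that this value is the trace of a $K$-theory class attached to the hull of the solid \cite{Bel}. Much work has gone into computing the resulting group of labels. The pinwheel tiling is treated by Moustafa in \cite{Mou1,Mou2}, and the general problem is discussed in \cite{ADRS,Mat}.

\bigskip
Such a computation is informative only if there are gaps to label. In dimension one there are usually many. A generic limit-periodic potential gives Cantor spectrum \cite{Mos,AS}, even of measure zero \cite{DFL}. For a large class of hulls, all labels occur generically \cite{ABD}.

In higher dimension the evidence has pointed the other way. Periodic operators have finitely many gaps: this is the Bethe--Sommerfeld conjecture, proved by Parnovski \cite{Par}. The spectrum still contains a half-line for planar limit-periodic potentials which are very well approximated by periodic ones \cite{KL}, and for quasi-periodic trigonometric polynomials with typical frequencies \cite{KPS}.

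The examples with Cantor spectrum given by Damanik, Fillman and Gorodetski \cite{DFG}, and later in \cite{HLQZ}, are sums of one-dimensional operators. Kachkovskiy, Parnovski and Shterenberg \cite{KaPS} recently obtained generic Cantor spectrum for lattice operators with discontinuous monotone potentials, in the regime of perturbative localization. These results do not tell whether a metal can be made insulating by a weak potential. We prove that it always can.

\bigskip
\noindent\textbf{Theorem A :} \textit{Let $d\geq2$, and let $V$ be a smooth real function on $\RR^d$, periodic under a lattice $\Gamma$. Let $E\in\RR$, $m\geq0$ and $\varepsilon>0$. There is a smooth real function $W$, periodic under $2^j\Gamma$ for some $j$, such that
$$\|W\|_{C^m}<\varepsilon\qquad\text{and}\qquad E\notin\Sp(H_{V+W}).$$}

For $0\leq m\leq\infty$, let $LP^m$ be the closure, for uniform convergence of the derivatives of order at most $m$, of the smooth real functions which are periodic under some $2^j\Gamma$.

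\bigskip
\noindent\textbf{Theorem B :} \textit{Let $d\geq2$ and $0\leq m\leq\infty$. For $V$ in a dense $G_\delta$ subset of $LP^m$, the spectrum of $H_V$ has neither interior nor isolated points, and the labels of its gaps are dense in $(0,\infty)$.}

\bigskip
To explain the proof, take $E=0$. A large potential could cut space into boxes by walls, and a small shift of the eigenvalues of a box would then open a gap. We imitate such walls with a small potential. Section \textbf{2} collects the tools.

In section \textbf{3}, we perturb $V$ so that one band has a nondegenerate local minimum at energy $0$. We call it a valley. The rest of the Fermi surface is left as it is, and we assume nothing about its shape.

In section \textbf{4}, slowly varying wells of size $M$ trap states in the valley. These resonators solve the equation up to $M^{-N}$, with $N$ as large as we like. They therefore respond strongly to potentials which are much too small to affect anything else. Such potentials couple neighboring resonators in any prescribed way. They also couple some of them, the ports, to the medium.

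The resonators are far too sparse to carry all the waves which cross a wall. In section \textbf{5} we remove this obstacle. When the ports act as random scatterers, the waves in a cube of side $r$ are determined, to high precision, by much fewer than $r^{d-1}$ samples. This step uses that the operator is real.

In section \textbf{6}, we rewrite the walls as a quadratic form in the samples. We then realize this form as a circuit of resonators placed inside the boxes. Every loss is a power of $M$ which does not depend on $N$, so the errors can be absorbed.

\bigskip
Several ingredients are borrowed. Parnovski and Shterenberg \cite{PS} enlarge the period to improve the Hessian at the edge of an existing gap. The two-scale expansions are those of homogenization theory \cite{BLP}. Counting eigenvalues by averaging is due to Wegner \cite{Weg}, and the use of Cauchy variables to Lloyd \cite{Llo}. Lemma \ref{mart} is a finite-volume relative of Kotani's principle that reflectionless media are deterministic \cite{Kot}. Selecting points by doubling a determinant is familiar from sequential estimation \cite{APS}. Simulating an interaction graph on a lattice is in the spirit of perturbative gadgets \cite{OT}.

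\section{Reminders}

\subsection{Integrated density of states and gap labels}

The elements of $LP^0$ are the continuous functions on the hull $\varprojlim\RR^d/2^j\Gamma$, read along one orbit. Like the hull of a tiling, this space is foliated by copies of $\RR^d$ and has a Cantor transversal.

The integrated density of states $\cN_V(E)$ is the number of eigenvalues up to $E$ per unit volume. It is nondecreasing and goes from $0$ to $\infty$. Its points of increase form $\Sp(H_V)$, and
\begin{equation}\label{ids}
\cN_V(E-\|W\|_\infty)\leq\cN_{V+W}(E)\leq\cN_V(E+\|W\|_\infty)
\end{equation}
(see \cite{Shu}). For periodic $V$ it is continuous, since there is no flat band \cite[XIII.16]{RS}. The \textbf{label} of a gap is the value of $\cN_V$ on it. By \eqref{ids} and periodic approximation, every label lies in $\operatorname{vol}(\RR^d/\Gamma)^{-1}\ZZ[\frac12]$.

\subsection{Bloch waves and valleys}

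Let $H$ be the sum of a real positive second order operator with constant coefficients and of a smooth real $\Gamma$-periodic potential. It is the direct integral of its restrictions $H(k)$ to the functions satisfying $f(x+\gamma)=e^{ik\cdot\gamma}f(x)$ for $\gamma\in\Gamma$. Here $k\in\RR^d/\Gamma^*$. We write $Q(D)=Q(-i\nabla)$ for a quadratic form $Q$.

\begin{defi}
$H$ has a \textbf{valley} at $k_0\in\frac12\Gamma^*$ if $0$ is a simple eigenvalue of $H(k_0)$, and if the corresponding band function is $\lambda(k_0+\xi)=Q(\xi)+O(|\xi|^3)$ with $Q$ positive definite. We denote by $u$ a real eigenfunction with mean square $1$.
\end{defi}

We fix $\beta>0$ such that $|\xi|^2\|f\|\leq C\|H(k_0+\xi)f\|$ for $|\xi|\leq3\beta$. We write $v_\beta$ for the part of $v$ with quasimomentum $|k-k_0|<\beta$.

Let $w(x,X)$ be smooth, real and periodic in $x$. Let $\overline w(X)$ be the mean of $u^2w$ in $x$, and put $X=hx$. The two-scale expansion is the identity of formal series
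\begin{equation}\label{two}
(H+h^2w)\,T\varphi=h^2u\,L\varphi,\qquad T=\sum_{j\geq0}h^jT_j,\quad L=\sum_{j\geq0}h^jL_j,
\end{equation}
for functions $\varphi(X)$, with $T_0=u$ and $L_0=Q(D)+\overline w$. The $T_j$ and $L_j$ are real differential operators in $X$. The operator $T_j$ has order at most $j$, its coefficients have the periodicity of $u$ in $x$, and those of order $j$ do not involve $w$.

Indeed, the equation of order $j$ reads $H(k_0)T_j=F_j+uL_{j-2}$, where $F_j$ is known from the lower orders. One chooses $L_{j-2}$ to make the right side orthogonal to $u$. For $j=1$ nothing is needed, because $\nabla u\perp u$. For $j=2$ one finds the second order perturbation formula for $Q$.

\begin{lem}\label{reduc}
Suppose that $w$ and each of its derivatives are bounded by a power of $|\log h|$. If $\|v\|\leq1$ and $\|(H+h^2w(x,hx))v\|\leq Ch^3$, then for small $h$ there is $\varphi$ with $\|\varphi\|\leq1$ and
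$$\|v_\beta-h^{d/2}u\,\varphi(h\,\cdot)\|\leq h^{1/3},\qquad\|(Q(D)+\overline w)\varphi\|\leq h^{1/3}.$$
This holds on $\RR^d$, and uniformly on all tori compatible with the periods.
\end{lem}

\noindent The proof is given in Appendix \textbf{A}.

\subsection{Three estimates}

\noindent\textbf{(E1)} If a set $O$ contains a ball of radius $\delta$ in each cube of a grid of side $R$, then
$$\|v\|\leq C_{\delta,R}\big(\|Hv\|+\|v\|_{L^2(O)}\big).$$
Indeed, by compactness and unique continuation, the norm of $v$ on a cube is at most $\varepsilon$ times its norm on the tripled cube, plus $C_\varepsilon$ times the local norms of $Hv$ and $v|_O$. One then sums over the cubes.

\medskip
\noindent\textbf{(E2)} Let $A_s$ be a smooth family of bounded selfadjoint perturbations of a selfadjoint operator with discrete spectrum bounded below. Suppose that $\la v,\partial_sA_sv\ra\geq c$ for each unit eigenvector with eigenvalue in $[-\gamma,\gamma]$. Then each ordered eigenvalue crosses this interval at most once, and spends a time at most $2\gamma/c$ in it.

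\medskip
\noindent\textbf{(E3)} (\cite[Theorem 1.4]{Tro}) Let $Z_j$ be independent, centered, selfadjoint $n\times n$ matrices with $\|Z_j\|\leq a$ and $\|\sum\EE Z_j^2\|\leq b$. Then $\|\sum Z_j\|\geq t$ has probability at most $2n\exp(-t^2/(2b+2at/3))$.

\section{Construction of valleys}

\subsection{A perturbation which preserves one solution}

\begin{lem}\label{Y}
Let $u\neq0$ be a real periodic solution of $H_Vu=0$. Put
$$Y=Vu^2+3|\nabla u|^2,\qquad q(v)=\int|u\nabla v-v\nabla u|^2.$$
\begin{enumerate}[(i)]
\item On $\RR^d$, on a torus or in a Bloch fiber, $\la v,Yv\ra=q(v)-\re\la u^2v,H_Vv\ra$.
\item A solution of $H_Vv=0$ with $q(v)=0$ is a multiple of $u$.
\item For small $\tau$, the function $u_\tau=u+\tau u^3$ solves $H_{V_\tau}u_\tau=0$, where $V_\tau=V+2\tau Y/(1+\tau u^2)$.
\end{enumerate}
\end{lem}

\begin{pf}
For (i), expand the square, integrate by parts and use $\Delta u^2=2Vu^2+2|\nabla u|^2$. In (ii), $v/u$ is constant on some ball, and unique continuation applies. Point (iii) is a direct computation.
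\end{pf}

So $V_\tau$ keeps one eigenvalue at $0$. Any other zero eigenvalue becomes $c\tau+O(\tau^2)$ with $c>0$.

\subsection{The first valley}

\begin{prop}\label{mother}
Let $V$ be smooth and $\Gamma$-periodic, with $0\in\Sp(H_V)$. Arbitrarily close to $V$ in $C^\infty$, there is a potential with period lattice $2^j\Gamma$ whose operator has a valley at $k=0$ for this lattice.
\end{prop}

\begin{pf}
Some fiber with dyadic $k$ has an eigenvalue close to $0$. After subtracting a small constant and enlarging the period, we have a real periodic solution $u$. Lemma \ref{Y} makes it simple. Its band function $\lambda$ is even. For $\|u\|=1$ its quadratic part is
\begin{equation}\label{hess}
Q(\xi)=|\xi|^2-4\la\partial_\xi u,H^{-1}\partial_\xi u\ra,
\end{equation}
where $H^{-1}$ is the inverse of $H(0)$ on the complement of its kernel. Suppose that $Q$ is positive definite on a subspace $F$ of dimension $n<d$. We show how to reach dimension $n+1$.

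Near $0$, the equation $\partial_F\lambda=0$ defines an analytic manifold of dimension $d-n$. It is formed by the minima of $\lambda$ along the translates of $F$. We may assume that $\lambda$ is not constant on it. Otherwise, replace $V$ by $V_\tau$. The value at $k=0$ remains $0$, while by Lemma \ref{Y} the value of any other of these minima has a positive derivative in $\tau$.

Hence, arbitrarily near $0$, there are points where $\nabla\lambda$ is nonzero and orthogonal to $F$. Take a dyadic point $k_1$ close to one of them. Then $g=\nabla\lambda(k_1)\neq0$, and $\lambda''(k_1)$ is positive definite on an $n$-dimensional subspace $F'$ of $g^\perp$. Subtract the constant $\lambda(k_1)$, and enlarge the period so that the Bloch wave $v$ at $k_1$ becomes periodic.

Since $g\neq0$, the original quasimomenta $k_1$ and $-k_1$ are distinct. So $u'=\sqrt2\re v$ and $u''=\sqrt2\im v$ are orthonormal when $\|v\|=1$. Let $P$ be the projection on the periodic kernel, whatever its dimension. The function $\partial_\xi v$ has original quasimomentum $k_1$, where the kernel is spanned by $v$. Therefore
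$$P\partial_\xi u'=-\tfrac12(g\cdot\xi)\,u'',\qquad|\xi|^2-4\la\partial_\xi u',H^{-1}\partial_\xi u'\ra=\tfrac12\lambda''(k_1)(\xi,\xi).$$

Now apply Lemma \ref{Y} to $u'$, with $\tau<0$ small. The eigenvalue $0$ becomes simple. The other eigenvalues coming from $\Ran P$ are negative and of size $|\tau|$. The component of $\partial_\xi u'_\tau$ on their eigenvectors is $-\frac12(g\cdot\xi)u''+O(|\tau||\xi|)$. So \eqref{hess} gives
$$Q_\tau(\xi)\geq\tfrac12\lambda''(k_1)(\xi,\xi)+\frac{c}{|\tau|}(g\cdot\xi)^2-C|\tau||\xi|^2.$$
For small $|\tau|$, this is positive definite on $F'\oplus\RR g$.
\end{pf}

\subsection{Valleys of the effective operator}

A weak potential $h^2p(hx)$ acts in the valley as $Q(D)+p$, and $p$ need not be small. We use this freedom to obtain several valleys. They will carry states which overlap without interacting.

\begin{prop}\label{daughter}
Let $Q$ be positive definite and let $\Gamma$ be a lattice. There are a sublattice whose index is a power of two, which we identify with $\ZZ^d$ by a linear change of coordinates, and a smooth $\ZZ^d$-periodic function $p$, such that:
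\begin{enumerate}[(i)]
\item $Q(D)+p$ has a valley at each $\sigma\in\{0,\pi\}^d$, and its other fibers are invertible;
\item the squares $u_\sigma^2$ of the corresponding eigenfunctions are linearly independent.
\end{enumerate}
\end{prop}

\begin{pf}
Suppose first that $Q$ is diagonal and $\Gamma=\ZZ^d$. Put $\nu=2^d$.

In one variable, let $c_0<\dots<c_{2\nu-1}$ be given. Take $2\nu$ short disjoint intervals in the circle. On the $n$-th interval, give the potential the constant value for which the first Dirichlet eigenvalue is $c_n$. Add a large multiple of a smooth function which is nonnegative and vanishes exactly on the intervals.

As this multiple grows, the first $2\nu$ bands shrink to the points $c_n$, and their eigenfunctions concentrate on the respective intervals. The other bands are as high as we wish if the intervals are short. The convergence is locally uniform in $(c_n)$. So Brouwer's theorem lets us adjust the constants to put the bottoms of the bands exactly at the $c_n$. By the theory of Hill's equation, band $n$ attains its bottom only at $k=n\pi$ modulo $2\pi$, and it does so nondegenerately.

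Enumerate $\{0,1\}^d$ as $\epsilon^1,\dots,\epsilon^\nu$, and put
$$n_1(j)=2(\nu-j)+\epsilon^j_1,\qquad n_i(j)=2(j-1)+\epsilon_i^j\quad(i\geq2).$$
For $i\geq2$, choose increasing levels $c^i_n$, all rationally independent. Set $c^1_{n_1(j)}=-\sum_{i\geq2}c^i_{n_i(j)}$. Complete these values generically to an increasing sequence $c_n^1$. Then $\sum_ic^i_{n_i}=0$ only for the $\nu$ multi-indices $n(j)$. So the sum of the $d$ one-dimensional potentials satisfies (i). It satisfies (ii) because the $u_\sigma^2$ concentrate on disjoint boxes.

By (ii) and the implicit function theorem, a small change of $Q$ can be compensated by a small change of $p$ which keeps the $\nu$ eigenvalues at $0$. The band functions are even about each $\sigma$, so (i) and (ii) persist.

In general, apply the Gram--Schmidt process for $Q$ to a basis of $\Gamma^*$. Approximate its unipotent matrix by one with dyadic entries, and divide the resulting basis by a large power of two. The dual basis spans a sublattice of $\Gamma$ whose index is a power of two. In this basis $Q$ is, up to a factor, as close as we wish to a fixed diagonal form.
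\end{pf}

\section{A lattice of resonators}

Let $H_0=-\Delta+V$ have a valley at $0$, with data $u,Q,\beta$. Let $Y$ and $q$ be as in Lemma \ref{Y}. We fix the coordinates and the potential $p$ of Proposition \ref{daughter}, and write $Q_\sigma$ for the forms of its valleys. We also fix smooth periodic functions $P_\sigma$ such that $P_\sigma u_{\sigma'}^2$ has mean $\delta_{\sigma\sigma'}$.

Let $\eta^{-1}$ be a large power of two, and put
$$h=\eta^{10},\quad M=(h\eta)^{-1},\quad\mu=(\log M)^2,\quad X=hx,\quad Z=\eta X=x/M.$$
A \textbf{node} is a point $n\in\ZZ^d$ in the variable $Z$. Two nodes are \textbf{adjacent} if $|n-n'|_\infty\leq1$. Given a power of two $b\geq2$, we group the nodes in cubes of side $b$, called \textbf{cells}. We use the same word for the corresponding cubes of $\RR^d$.

\begin{prop}\label{hard}
There is $C_0$, depending only on $H_0$ and $p$, with the following property. Fix $b$, $m$ and $N\geq2C_0$. Let $M$ be large, and let $\ell$ be a power of two with $M^{2C_0}\leq\ell\leq M^N$. Then the following real objects exist, compatibly with translations by $\ell$ cells.
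\begin{enumerate}[(a)]
\item An operator $H_1=H_0+W_1$ with $\|W_1\|_{C^m}=o(1)$, and functions $\psi_n$ supported in $|Z-n|_\infty<1$. The map $\Psi:\delta_n\mapsto\psi_n$ satisfies
$$\Psi^*\Psi=1+o(1),\qquad\|H_1\Psi\|\leq M^{-N}.$$
\item For each bounded real symmetric matrix $J$ supported on pairs of adjacent nodes, a smooth potential $\cK(J)$ with
$$\Psi^*\cK(J)\Psi=J,\qquad\|\cK(J)\|_{C^m}\leq C\sup|J_{nn'}|.$$
\item A smooth potential $U$ with $|U|\leq C$, $\|U\|_{C^m}\leq CM^{C_0m}$ and $\Psi^*U\Psi=0$, and one node $n(j)$ in each cell $j$, called its \textbf{port}. With $A=H_1+\Psi\Psi^*$ and $B\delta_j=U\psi_{n(j)}$, one has
\begin{equation}\label{obs}
\|v\|\leq M^{C_0}\big(\|Av\|+\|B^*v\|\big)
\end{equation}
on $\RR^d$ and on each torus whose side is a multiple of $\ell$ cells.
\end{enumerate}
\end{prop}

The operator $A$ describes the medium once the resonators have been moved away from energy $0$. Inequality \eqref{obs} says that the ports see every wave of this medium.

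The proof takes the rest of this section. Constants, and exponents of $\mu$, may depend on $b,m,N$. Exponents written $M^{\pm C}$ do not.

\subsection{The functions $\psi_n$}

Write $\square_n(t)=n+[-t,t]^d$. Let $\theta(Z)=\sum_i\theta_1(Z_i)$, where $\theta_1$ is smooth, even and convex, and vanishes exactly on $[-0.7,0.7]$. Let $\theta'$ be a smooth function which is linear near each of the points $(\pm\frac12,\dots,\pm\frac12)$. We choose its $2^d$ gradients there so that distinct unordered pairs have distinct sums. Put
$$a_n(Z)=\exp\big(-\mu\theta(Z-n)-\theta'(Z-n)\big).$$
The \textbf{color} of $n$ is $\sigma=\pi n$ modulo $2\pi$. The cubes $\square_n(0.95)$ of one color are disjoint.

For a parameter $s\in[0,1]$, we look for
$$W_1=h^3sY(x)+h^2w(X),\qquad w=p(X)+\eta^2\sum_\sigma w_\sigma(Z)P_\sigma(X),$$
with $w_\sigma=\sum_j\eta^jw_{\sigma,j}$. Apply \eqref{two} to the potential $w+hsY$. By Lemma \ref{Y}, the mean of $Yu^2$ is zero. Hence $L=Q(D)+w+O(h)$, and $s$ occurs in $L$ only from order $h^2$ on.

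For $n$ of color $\sigma$, we solve $L\varphi_n=0$ formally with
$$\varphi_n=a_n(Z)\sum_{j\geq0}\eta^j\varphi_{n,j}(X,Z),\qquad\varphi_{n,0}=u_\sigma(X),$$
where each $\varphi_{n,j}$ has quasimomentum $\sigma$ in $X$. Since $h=\eta^{10}$, the equation of order $\eta^j$ is
$$(Q(D_X)+p)\varphi_{n,j}=F_j-\sum_{\sigma'}w_{\sigma',j-2}P_{\sigma'}u_\sigma.$$
Here $F_j$ is real, is local in $Z$, and involves only terms found earlier. For $j=1$ the equation is always solvable. For $j\geq2$ it is solvable exactly when $w_{\sigma,j-2}$ is the mean of $F_ju_\sigma$.

We define $w_{\sigma,j-2}$ near $n$ as this mean, multiplied by a cutoff which is $1$ on $\square_n(0.9)$ and is supported in $\square_n(0.95)$. For $j=2$ we add $\mu^2$ times the complementary cutoff. Having done this for all colors, we obtain $\varphi_{n,j}$ by inverting the operator on $u_\sigma^\perp$. The equations then hold on $\square_n(0.9)$. In particular,
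\begin{equation}\label{witten}
(Q_\sigma(D)+w_{\sigma,0})a_n=0\quad\text{on }\square_n(0.9).
\end{equation}
So $w_{\sigma,0}\geq-C\mu$ everywhere, and $w_{\sigma,0}\geq c\mu^2$ outside the cubes $\square_n(0.75)$ of color $\sigma$.

Each coefficient, and each of its derivatives, is bounded by a power of $\mu$. Truncate all the series at a high order, and put
$$\psi_n=c_MM^{-d/2}\,\chi(Z-n)\,T\varphi_n.$$
Here $\chi$ is $1$ on $\square_0(0.8)$ and is supported in $\square_0(0.9)$, and $c_M=\|\chi a_0\|^{-1}$ has a positive limit. The cutoff produces an error $O(e^{-c\mu})$. So $\|H_1\Psi\|\leq M^{-N}$ if the order is high enough.

The leading term of $\psi_n$ is a multiple of $u(x)u_\sigma(X)a_n(Z)$, and different $u_\sigma$ are orthogonal. This proves (a), for every $s$. We also note that
\begin{equation}\label{ds}
\partial_sW_1=h^3(Y+o(1)),\qquad\|\partial_sPsi\|\leq C,
\end{equation}
where $\partial_sPsi$ stands for the derivative $\partial_s\Psi$.

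Near a point of $(\frac12+\ZZ)^d$, only the $2^d$ nearest nodes have $\psi_n\neq0$. Their products $a_na_{n'}$ are multiples of distinct exponentials there. So the functions $a_na_{n'}(Z)\,u_\sigma u_{\sigma'}(X)$ are linearly independent. Choose dual functions $g(Z,X)$ which are smooth, $2\ZZ^d$-periodic in $X$, and supported near this point in $Z$.

The finite matrix formed by the integrals $\int g(x/M,hx)\psi_n\psi_{n'}\,dx$ converges to an invertible matrix. Hence these entries can be prescribed exactly, without affecting any other entry. Every adjacent pair occurs at one such point at least. This proves (b).

\subsection{The valley contains no other state}

We now work on the torus whose side is $\ell$ cells.

\begin{lem}\label{novalley}
For all $s$ and $v$, one has $\|v_\beta\|\leq M^3\big(\|Av\|+M^{-N}\|v\|\big)$.
\end{lem}

\begin{pf}
Applying $\Psi^*$ to $Av$ gives
\begin{equation}\label{psiv}
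\|\Psi^*v\|+\|H_1v\|\leq C\big(\|Av\|+M^{-N}\|v\|\big).
\end{equation}

Suppose first that $\|v\|=1$ and $\|Av\|\leq h^3$. We claim that $\|v_\beta\|=o(1)$. Lemma \ref{reduc} gives an envelope $\varphi$ for $v_\beta$ with
$$\|(Q(D)+w)\varphi\|\leq h^{1/3}\leq\eta^3.$$
By Proposition \ref{daughter}(i), the part of $\varphi$ away from the $2^d$ valleys is $o(1)$. Apply Lemma \ref{reduc} again at each valley, with $\eta$ in place of $h$. We obtain envelopes $\phi_\sigma(Z)$ such that $\|(Q_\sigma(D)+w_{\sigma,0})\phi_\sigma\|=o(1)$.

By the lower bounds on $w_{\sigma,0}$, the mass of $\phi_\sigma$ outside the cubes $\square_n(0.75)$ is $O(1/\mu)$. A quadratic partition of unity therefore splits $\phi_\sigma$ into a remainder and pieces $\phi$ supported in the cubes $\square_n(0.9)$, and changes the total energy by $o(1)$. The remainder has norm $o(1)$ and nonnegative energy.

By \eqref{witten}, the energy of a piece is $\int Q_\sigma(\nabla(\phi/a_n))\,a_n^2$. Up to a bounded factor, $a_n^2$ is a product of log-concave weights on bounded intervals. It thus satisfies a Poincar\'e inequality uniformly in $\mu$. So $\phi_\sigma$ is within $o(1)$ of the span of the truncated $a_n$, and $v_\beta$ is within $o(1)$ of $\Ran\Psi$.

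The $\psi_n$ are finite sums of periodic functions multiplied by smooth slowly varying ones. Up to $O(h^\infty)$, their quasimomentum is therefore in $|k|<\beta/2$. Hence $\Psi^*v_\beta=\Psi^*v+O(h^\infty)=o(1)$, which proves the claim.

Now let $v$ be any unit vector. Multiplication by $h^2w(hx)$ has norm $O(h^2)$. Up to $O(h^\infty)$, it moves quasimomenta by at most $h^{1/2}$. The periodic operator $H_0+h^3sY$ has a bounded inverse on $\beta/2\leq|k|\leq2\beta$. So the norm of $v$ on an annulus inside this zone is at most $C\|H_1v\|+O(h^\infty)$, plus $Ch^2$ times its norm on a slightly wider annulus.

By iteration, the part of $v$ near $|k|=\beta$ is at most $C\|H_1v\|+O(h^\infty)$. With \eqref{psiv}, this gives $\|Av_\beta\|\leq C(\|Av\|+M^{-N})$. Finally the claim, applied to $v_\beta/\|v_\beta\|$, forces $\|Av_\beta\|\geq h^3\|v_\beta\|$.
\end{pf}

\subsection{Choice of the ports}

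Let $\zeta=M^{-C_1}$, with $C_1$ to be fixed below, and suppose $N\geq C_1$. Let $P$ be the spectral projection of $A$ on $[-\zeta,\zeta]$. By \eqref{psiv} and Lemma \ref{novalley}, a unit vector $v\in\Ran P$ satisfies $\|H_0v\|=o(1)$ and $\|v_\beta\|\leq2M^3\zeta$.

\medskip
\noindent\textit{There are few such states.} By Lemma \ref{Y}(ii) and compactness, $q(f)+\|H_0f\|^2\geq c\|f\|^2$ in the fibers with $|k|\geq\beta$. So $\la v,Yv\ra\geq c/2$. Then \eqref{ds} and \eqref{psiv} give $\la v,\partial_sA\,v\ra\geq ch^3/4$.

The number of eigenvalues below $1$ is at most a constant times the volume. By (E2), we can fix $s$ so that the rank of $P$ is at most $Ch^{-3}\zeta$ times the volume. Since $A$ commutes with the translations $Z\mapsto Z+2n$, this trace is evenly distributed, and
\begin{equation}\label{lev}
\|P\,1_{\operatorname{supp}\psi_n}\|^2\leq\operatorname{Tr}(1_{\operatorname{supp}\psi_n}P)\leq M^C\zeta.
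\end{equation}

\noindent\textit{They overlap the resonators.} By strong unique continuation, the $u_\sigma$ vanish to order at most some $n_0$. Hence $\sum_{|\alpha|\leq n_0}|\partial_X^\alpha\varphi_n|\geq c$ over $\square_n(0.7)$. These cubes cover space.

Consider $f(x)=\varphi_n(hx)$ on a cube of large fixed side $R$ in this region. After rescaling to the unit cube, Taylor's formula gives $f=\kappa(\Pi+o(1))$ in every $C^k$. Here $\kappa\geq ch^{n_0}$, and $\Pi$ is a polynomial of degree at most $n_0$ and supremum norm $1$.

So the cube contains a period cell of $u$ on which $|f|\geq\kappa/2$, and on which the derivatives of $f$ are $O(\kappa/R)$. There $T\varphi_n=uf+O(\kappa/R)$. For $R$ large, it follows that $|\psi_n|\geq M^{-C}$ on a ball of fixed radius. Then (E1) gives $\sum_n\|\psi_nv\|^2\geq M^{-C}$.

Let $(\chi_i)$ be a smooth partition of unity with mesh $\delta$. Poincar\'e's inequality gives
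$$\|f\|^2\leq C\delta^{-d}\sum_i\Big|\int\chi_if\Big|^2+C\delta^2\|\nabla f\|^2.$$
Taking for $\delta$ a suitable negative power of $M$, we obtain
\begin{equation}\label{mean}
\sum_{n,i}|\la\chi_i\psi_n,v\ra|^2\geq M^{-C}.
\end{equation}
The exponents in \eqref{lev} and \eqref{mean} do not depend on $C_1$.

\medskip
\noindent\textit{Random ports see them.} Let $U_0=\sum\pm\chi_i$, with independent random signs. Choose the nodes $n(j)$ independently and uniformly in their cells, and put $b_j=PU_0\psi_{n(j)}$.

By \eqref{mean}, $\sum\EE\,b_jb_j^*\geq M^{-C}P$. We always have $\sum b_jb_j^*\leq C$, and \eqref{lev} gives $\|b_j\|^2\leq M^C\zeta$. The $b_j$ are independent within each of the $2^d$ parity classes of cells. The rank of $P$ is at most a power of $M$. Apply (E3) to each class. If $C_1$ is large, some outcome satisfies $\sum b_jb_j^*\geq M^{-C}P$.

Put $U=U_0-\cK(\Psi^*U_0\Psi)$, so that $\Psi^*U\Psi=0$. The correction is bounded, smooth and slowly varying. So its products with the $\psi_n$ have quasimomentum $|k|<\beta$, up to $O(h^\infty)$. Its contribution to $B^*v$ is thus $O(M^3\zeta)$. For $C_1$ large we get $\|B^*v\|\geq M^{-C}\|v\|$ on $\Ran P$. Since $\|(1-P)v\|\leq\zeta^{-1}\|Av\|$ for every $v$, this proves \eqref{obs} on our torus, with a constant $M^{C_0}/4$ for a suitable $C_0\geq C_1$.

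On $\RR^d$ or on a larger torus, use a quadratic partition of unity at the scale of $\ell/10$ cells. Each piece fits in our torus. The commutators with $A$ and $B^*$ contribute $O(1/\ell)(\|v\|+\|Av\|)$, which is absorbed since $\ell\geq M^{2C_0}$. Proposition \ref{hard} is proved.

\section{Sampling the waves of a random reciprocal medium}

This section is independent of the previous ones. Write $Q_t=\{j\in\ZZ^d:|j|_\infty\leq t\}$.

\begin{theo}\label{samp}
There is $C=C(d)$ with the following property. Fix $N'$, let $\rho$ be a large integer, and let $r\geq\rho^{200d}$ be an integer. Let $S$ be an operator on $\ell^2(\ZZ^d)$ with
$$S^T=S,\qquad\|S\|<1,\qquad S_{jj'}=0\ \text{ if }|j-j'|_\infty>\rho.$$
Let $\omega$ be a diagonal unitary operator whose entries on $Q_{5r}$ are independent and uniform on the circle. With probability $1-O(1/\rho)$, there is a set $\cX\subset Q_{3r}$ such that:
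\begin{enumerate}[(i)]
\item for all $\xi$,
$$\|\xi\|_{Q_r}\leq r^C\big(\|(1-\omega S)\xi\|_{Q_{4r}}+\|\xi\|_\cX\big)+r^{-N'}\|\xi\|;$$
\item the points of $\cX$ can be joined to any given face of $Q_{5r}$ by lattice paths in $Q_{5r}$, with at most $C$ paths through each point.
\end{enumerate}
\end{theo}

Put $\partial_t=Q_{t+\rho}\setminus Q_t$, so that $|\partial_t|\leq C\rho r^{d-1}$ for $t\leq4r$. Let $G_t$ be the inverse of the compression of $1-\omega S$ to $Q_t$. If $f=(1-\omega S)\xi$, then
\begin{equation}\label{green}
\xi=G_t1_{Q_t}\big(f+\omega S1_{\partial_t}\xi\big)\qquad\text{on }Q_t.
\end{equation}

\subsection{Two averages}

\begin{lem}\label{weg}
Let $R$ be the compression of $G_t$ to a set of $n$ points. The expected number of singular values of $R$ larger than $\lambda$ is at most $4n/\lambda$.
\end{lem}

\begin{pf}
We have $\re R\geq0$ for $\omega$ in the closed polydisc. So $R'=R(R+\lambda)^{-1}$ is holomorphic there, and $\EE R'=R'|_{\omega=0}=(1+\lambda)^{-1}$. Moreover $\re R'\geq R'^*R'$. Hence $\EE\|R'\|_{HS}^2\leq n/\lambda$. If $\|Rw\|>\lambda\|w\|$, then $x=(R+\lambda)w$ satisfies $\|R'x\|\geq\|x\|/2$. The result follows by the min-max principle.
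\end{pf}

In particular, we may assume that $\|G_t\|\leq r^{d+2}$ for all $t\leq4r$.

Fix $t$ between $3r$ and $4r$. Consider the layers $\partial_{t-n\rho}$ and the shells $\Sigma_n=Q_t\setminus Q_{t-n\rho}$. Put
$$S_n=S(1-\omega1_{\Sigma_n}S)^{-1},\qquad T_n=1_{\partial_{t-(n+1)\rho}}\,S_n\,1_{\partial_t}.$$
Thus $T_n$ is the transmission matrix of $\Sigma_n$.

\begin{lem}\label{mart}
There is $n$, with $1\leq n\leq r^{1/2}$, such that $\EE\|T_n\|_{HS}^2\leq C\rho\,r^{d-5/4}$.
\end{lem}

\begin{pf}
The Neumann series shows that $S_n$ is symmetric. Its compression to the complement of $\Sigma_n$ is a contraction. Indeed, let $e$ vanish on $\Sigma_n$, and put $\xi=(1-\omega1_{\Sigma_n}S)^{-1}e$. Then $\xi=e$ outside $\Sigma_n$ and $|\xi|=|S\xi|$ on $\Sigma_n$, while $\|S\xi\|\leq\|\xi\|$. So the reflection matrix $F_n=1_{\partial_t}S_n1_{\partial_t}$ satisfies $\|F_n\|_{HS}^2\leq|\partial_t|$.

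Expand $F_{n+1}$ as a power series in the phases of the new layer $\Sigma_{n+1}\setminus\Sigma_n$. The constant term is $F_n$. By symmetry, the linear term is $\sum_j\omega_j\tau_j^T\tau_j$, where the $\tau_j$ are the rows of $T_n$. Distinct monomials are orthogonal, so
$$\EE\|F_{n+1}\|_{HS}^2\geq\EE\|F_n\|_{HS}^2+\EE\sum_j\|\tau_j\|^4.$$
For some $n\leq r^{1/2}$, the last term is at most $2|\partial_t|r^{-1/2}$. The Cauchy--Schwarz inequality gives the result.
\end{pf}

\subsection{Few waves enter the cube}

Suppose that $\xi=\omega S\xi$ on $Q_t$, and put $\xi'=(1-\omega1_{\Sigma_n}S)^{-1}1_{\partial_t}\xi$. The difference $\xi-\xi'$ vanishes on $\partial_t$. On $Q_t$ it satisfies $(1-\omega S)(\xi-\xi')=\omega T_n\xi$. By \eqref{green},
$$\xi=G_t\,\omega\,T_n\,1_{\partial_t}\xi\qquad\text{on }Q_{t-n\rho}.$$

Fix a large integer $J$. Put $t_i=4r-\lfloor ir/J\rfloor$ for $0\leq i\leq J$, and $\kappa=r^{d-1-1/20}$. For each $t_i$, choose $n$ by Lemma \ref{mart}. The map which sends $\xi|_{\partial_{t_i}}$ to $\xi|_{\partial_{t_{i+1}}}$ is the product of $\omega T_n$ and of a block of $G_{t_i}$ between two layers.

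By the two lemmas and Markov's inequality, the following holds with probability $1-O(1/\rho)$:
\begin{itemize}
\item at most $\kappa$ singular values of $T_n$ exceed $\rho r^{-1/10}$;
\item at most $\kappa$ singular values of the block of $G_{t_i}$ exceed $\rho^2r^{1/20}$.
\end{itemize}
Now $\rho^3r^{-1/20}\leq r^{-1/40}$. So the product of the $J$ maps is within $\delta=r^{-J/40}$ of an operator of rank at most $2J\kappa$.

For arbitrary $\xi$, put
$$\mathfrak e(\xi)=\|(1-\omega S)\xi\|_{Q_{4r}}+\|\xi\|_\cX+\delta\|\xi\|.$$
Using \eqref{green} on $Q_{4r}$, we have proved the following for $t=3r$, $\cX=\emptyset$ and $\nu=2J\kappa$.
\begin{equation}\label{inv}
\begin{gathered}\text{There is a subspace }\cV\subset\ell^2(\partial_t)\text{ of dimension at most }\nu\\
\text{such that }\dist(\xi|_{\partial_t},\cV)\leq r^C\mathfrak e(\xi)\text{ for all }\xi.\end{gathered}
\end{equation}

\subsection{Choice of the samples}

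We lower $\nu$ by adding well separated points to $\cX$. Put $c=1/(40d)$ and $s=r^{(1-c)/d}$. Assume \eqref{inv}. For $g\in\cV$, let $\widehat g=G_t1_{Q_t}\omega Sg$.

We select a set $\cX'\subset Q_t$ one point at a time. At each stage, consider the Hermitian form
$$\mathfrak q(g)=\delta^2\|g\|^2+\|\widehat g\|_{\cX'}^2\qquad\text{on }\cV.$$
We add a point $j$ if it is at distance at least $s$ from $\cX'$ and if $|\widehat g(j)|^2>\mathfrak q(g)$ for some $g$. Each addition at least doubles $\det\mathfrak q$. Since $\delta^2\leq\mathfrak q\leq r^C$, the process stops with $|\cX'|\leq C_J\nu\log r$.

Add $\cX'$ to $\cX$. Given $\xi$, let $g$ be the projection of $\xi|_{\partial_t}$ on $\cV$. By \eqref{green} and \eqref{inv}, $\xi=\widehat g+O(r^C\mathfrak e(\xi))$ on $Q_t$. So $|\xi(j)|\leq r^C\mathfrak e(\xi)$ at each point of $Q_t$ outside the $s$-neighborhood of $\cX'$.

This neighborhood has at most $C_J\nu s^d\log r$ points. Among the disjoint layers $\partial_{t'}$ with $t-r/(40d^2)\leq t'\leq t-\rho$, one meets it in at most
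$$C_J\,\nu\,\rho\,s^dr^{-1}\log r\leq\nu r^{-c/2}$$
points. Take for the new $\cV$ the vectors supported on these points. Then \eqref{inv} holds for $t'$ and $\nu r^{-c/2}$.

After at most $80d^2$ rounds we have $\nu<1$ and $t\geq r$. Then \eqref{green} gives $\|\xi\|_{Q_r}\leq r^C\mathfrak e(\xi)$. The exponent $C$ depends only on $d$, and not on $J$. A large $J$ gives (i).

\medskip
It remains to prove (ii). The set $\cX$ is a union of at most $80d^2$ sets which are $s$-separated, and $|\cX|\leq C_J\kappa\log r\leq s^{d(d-1)}$. So a cube of side $a$ contains at most
$$C\min\big(1+(a/s)^d,\ s^{d(d-1)}\big)$$
of its points.

Put a unit mass at each point of $\cX$. Spread it uniformly over successive nested cubes, whose sides double, until it fills $Q_{5r}$. Then move it straight to the given face. Moving one coordinate at a time, the step at scale $a$ loads each edge by at most $Ca^{1-d}$ per unit mass. The total load of an edge is thus at most
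$$C\sum_{a\text{ dyadic}}\min\big(a^{1-d}+a/s^d,\ (s^d/a)^{d-1}\big)\leq C.$$
A network with integer supplies and capacities which admits a flow admits an integer flow \cite{FF}. This flow gives the paths, and Theorem \ref{samp} is proved.

\section{Proof of the gap-opening theorem}

We may assume that $E=0\in\Sp(H_V)$. By Proposition \ref{mother}, we may also assume that $H_0=H_V$ has a valley. We apply Proposition \ref{hard}.

The integer $b$ will be fixed in section \ref{circuit}, in terms of $d$ only. The precision $N$ will be fixed last. From now on, lengths are counted in cells, and no exponent depends on $b$, $N$ or $N'$ unless this is displayed.

\subsection{The scattering matrix of the ports}

If $(A-iBB^*)v=f$, then $\|B^*v\|^2\leq\|v\|\|f\|$. So \eqref{obs} shows that $R=(A-iBB^*)^{-1}$ exists, with $\|R\|\leq M^C$.

Conjugation by an exponential weight of small rate $\epsilon$ changes $A-iBB^*$ by $O(\epsilon)$ as a map from $H^1$ to $L^2$. As in \cite{CT}, it follows that $R$ decays exponentially, at a rate $M^{-C}$.

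The identity $R-R^*=2iRBB^*R^*$ shows that
$$S=1+2iB^*RB$$
is unitary. It is symmetric because $A$ and $B$ are real. Let $\rho$ be a large fixed power of $M$. By truncating $S$ and multiplying it by $1-e^{-M}$, we get a symmetric strict contraction of range $\rho$, within $2e^{-M}$ of $S$. Put $r=\rho^{200d}$ and $\ell=32r$.

Let $t=(t_j)$ be $\ell$-periodic, with independent standard Cauchy entries on a period. Put
$$A_t=A+BtB^*,\qquad\omega=(t+i)(t-i)^{-1}.$$
The $\omega_j$ are uniform on the circle. Apply Theorem \ref{samp} to the cubes centered on $r\ZZ^d$, of which there are $32^d$ up to the period. Let $\cX$ now denote the periodic union of the sets obtained.

\begin{lem}\label{source}
With probability $1-o(1)$, we have $r^{-d-1}\leq|t_j|\leq r^{d+1}$ for all $j$, and every real $f$ of norm $1$ supported in one cell can be written
$$f=A_t\phi+Bc+e,\qquad\|\phi\|+\|c\|\leq r^C,\quad\|e\|\leq r^{C-N'}.$$
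Here $\phi\in H^2$ and $c\in\ell^2(\cX)$ are real and are supported within $10r$ of the cell.
\end{lem}

\begin{pf}
The bounds on $t$ follow from a union bound. Direct computation gives
$$f=A_tRf-B(t+i)B^*Rf,\qquad B(t+i)(1-S\omega)=-2iA_tRB\omega.$$
Up to an exponentially small error, $B^*Rf$ is supported in one of our translates of $Q_r$. By duality, Theorem \ref{samp}(i) gives
$$B^*Rf=(1-S\omega)g+c'+O(r^{C-N'}).$$
Here $g$ is supported in the translate of $Q_{4r}$, the vector $c'$ is supported in the corresponding set of samples, and both have norm at most $r^C$.

Take $\phi=Rf+2iRB\omega g$ and $c=-(t+i)c'$. Cutting off $\phi$ smoothly within distance $10r$ adds an exponentially small error. Finally take real parts.
\end{pf}

\subsection{Walls}

Let $\Lambda=r^{d+4}$. Divide each cell into at most $r^C$ equal small cubes, whose side in the variable $x$ is much less than $\Lambda^{-1/2}$. Let $\lambda$ be a large fixed power of $r$, and put $L=4\lambda^{2d}$.

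The \textbf{walls} are the hyperplanes on which some coordinate belongs to $L\ZZ$. Let $I$ be the set of the small cubes within distance $r$ of a wall. Let $F:\ell^2(I)\to L^2$ send each basis vector to the normalized characteristic function of its cube.

\begin{lem}\label{wall}
There are $t$ satisfying the conclusions of Lemma \ref{source}, and $\Lambda'\in[\Lambda,\Lambda+1]$, such that $\cA=A_t+\Lambda'FF^*$ is invertible with $\|\cA^{-1}\|\leq r^C$.
\end{lem}

\begin{pf}
Suppose $|t_j|\leq r^{d+1}$. On the torus of side $L$, consider $A_{t+s}+(\Lambda+s)FF^*$ for $0\leq s\leq r^{-d-1}$. By \eqref{obs}, a unit eigenvector whose eigenvalue has modulus at most $1/r$ satisfies $\|B^*v\|^2+\|F^*v\|^2\geq r^{-C}$. There are at most $r^C$ eigenvalues below $1$. By (E2), the inverse has norm at most $r^C$ for all but a fraction $o(1)$ of the values of $s$.

For each $s$, the laws of $t+s$ and $t$ are within $O(\ell^ds)=o(1)$ in total variation. So we can choose $t$ and $s$ such that $t+s$ also satisfies Lemma \ref{source}. We rename it $t$, and put $\Lambda'=\Lambda+s$.

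We now pass from the torus to $\RR^d$. For $v$ supported within distance $r$ of the walls, Poincar\'e's inequality on the small cubes gives
$$\|\nabla v\|^2+\Lambda'\|F^*v\|^2\geq\tfrac12\|\nabla v\|^2+\Lambda\|v\|^2.$$
The other terms of $\cA$ have bounded range, and their norm is much smaller than $\Lambda$. Test $\cA v$ against $g^2v$, where $g$ is $1$ up to distance $r/2$ from the walls, then decreases exponentially at rate $1$, and is cut off just before distance $r$. This gives Agmon's estimate
$$\|v\|_{H^1(\text{distance}<r/2)}\leq r^C\|\cA v\|+e^{-cr}\|v\|.$$

Cut $v$ smoothly at distance about $r/4$ from the walls. The estimate controls the part near the walls, and all the commutators. Each remaining piece lies in one box, and so can be viewed on the torus. Summing over the boxes gives $\|v\|\leq r^C\|\cA v\|+r^Ce^{-cr}\|v\|$.
\end{pf}

\subsection{Transfer of the walls to the ports}

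We consider real quadratic forms in $v\in H^2$ and in countably many scalar variables. We call such a form \textbf{tame} if the associated selfadjoint operator has an inverse of norm at most $r^C$, and if all its terms other than $-\Delta$ have norm at most $r^C$.

Tameness is preserved by triangular substitutions of norm at most $r^C$. It is also preserved, in both directions, by taking the Schur complement of a block of scalar variables whose inverse has norm at most $r^C$. All choices below are made $L$-periodically.

By Lemma \ref{wall}, the form
$$\la v,A_tv\ra+2\la v,Fy\ra-\|y\|^2/\Lambda',\qquad y\in\ell^2(I),$$
is tame. Lemma \ref{source}, applied to each column of $F$, gives
$$F=A_t\Phi+B\Theta+E',\qquad\|E'\|\leq r^{C-N'}.$$
The operators $\Phi$ and $\Theta$ have range $O(r)$ and norm at most $r^C$, and $\Theta$ takes its values in $\ell^2(\cX)$.

Substitute $v-\Phi y$ for $v$. We now fix $N'$ so large that $E'$ can be dropped. We find that
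$$\la v,A_tv\ra+2\la v,B\Theta y\ra+\la y,\Omega y\ra$$
is tame, where $\Omega=-1/\Lambda'-\Phi^*F-F^*\Phi+\Phi^*A_t\Phi$ has range $O(r)$.

Next, introduce one variable $\xi_j$ for each port. The last form is the Schur complement, with respect to $\xi$, of
\begin{equation}\label{form}
\la v,Av\ra+2\la v,B\xi\ra+\cJ(\xi,y),
\end{equation}
where
$$\cJ(\xi,y)=-\la\xi-\Theta y,\,t^{-1}(\xi-\Theta y)\ra+\la y,\Omega y\ra.$$
So \eqref{form} is tame. The medium now interacts only with the ports. Each off-diagonal entry of $\cJ$ joins a variable of $I$ to a variable of $I$ or $\cX$, at distance at most $r_0=C(d)r$.

\subsection{The circuit}\label{circuit}

We want to replace $\cJ$ by a matrix supported on adjacent nodes.

\medskip
\noindent\textit{Removing most variables.} A \textbf{panel} is a $(d-1)$-face of the grid $\lambda\ZZ^d$ which lies in a wall. Call a variable of $I$ \textbf{inner} if its distance to the $(d-2)$-skeleton of this grid exceeds $10r_0$, and \textbf{outer} otherwise. A cube of the grid contains at most $r^C\lambda^{d-2}$ outer variables. We choose $\lambda$ so that this is at most $\lambda^{d-1}$.

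The inner variables form one group for each panel, and different groups do not interact. Each group has at most $r^C$ elements. So we can add a small constant to its diagonal, without losing tameness, in such a way that its block has an inverse of norm at most $r^C$. We then eliminate all the inner variables.

The result is a tame form of the type \eqref{form}, in the ports and the outer variables. Say that an outer variable or a port of $\cX$ \textbf{belongs} to a panel if it is within $2r_0$ of it. Two different variables now interact only if they belong to a common panel.

\medskip
\noindent\textit{Wires.} We assign to each variable a connected set of at most $r^C$ cells. The set of a port contains its own cell. To the outer variables of a cube of the grid, we assign distinct starting cells in this cube, on the set
$$\{j:\ j_1+\dots+j_d\equiv0\bmod\lambda\}.$$
There are $\lambda^{d-1}$ such cells in the cube, and each line parallel to an axis contains one of them.

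Consider a panel, and call its normal direction vertical. For each outer variable which belongs to it, draw the vertical line from the starting cell up to height $\lambda^{2d}$ above the wall. For each port which belongs to it, first follow the path of Theorem \ref{samp}(ii) to the top face of its cube, and then draw the vertical line up to the same height.

In the vertical direction, only a bounded number of cubes of either size are involved. So each cell lies on a bounded number of these paths and lines. In particular, at most $C\lambda^{d-1}$ variables belong to the panel.

Give each of the $O(\lambda^{2d-2})$ pairs of these variables its own height between $3\lambda$ and $\lambda^{2d}$. At this height, join their two lines by a shortest horizontal path. Add this path to the set of one of the two variables.

The construction for a panel stays in a column of width $O(\lambda)$ and height $O(\lambda)+L/4$. Each cell meets a bounded number of such columns. Therefore each cell lies in at most $K=K(d)$ of our sets, and the sets of two interacting variables share a cell.

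\medskip
\noindent\textit{From cells to nodes.} We fix $b$ so large that the nodes of a cell can be partitioned into $K$ connected pieces, with any two pieces in the same cell, or in two cells with a common face, adjacent to each other.

To see that this is possible, draw the periodic graph which has $K$ vertices in each cube and these adjacencies. Trace it on a fine grid, divide each edge between its two ends, and grow the resulting sets to a partition. For $d\geq3$ the drawing has no crossings. For $d=2$ a crossing is made by two diagonal steps, which share no node.

Give each variable one piece in each of its cells, different variables receiving different pieces. In its own cell, a port variable receives the piece which contains the port. Each variable then owns a connected set of nodes. We choose a root in this set, taking the port in the case of a port variable.

We define a matrix $J$ on the nodes as a sum of four terms:
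\begin{itemize}
\item each diagonal entry of our form, placed at the corresponding root;
\item each off-diagonal entry, placed on a pair of adjacent nodes owned by the two variables;
\item $\Lambda_1\sum|\xi_n-\xi_{n'}|^2$, where the sum is over adjacent nodes with the same owner;
\item the identity on the nodes which have no owner.
\end{itemize}
Use as coordinates the values at the roots and the differences from these values. On the differences, the third term is at least $\Lambda_1r^{-C}$. So eliminating them gives back the previous form, up to $O(r^C/\Lambda_1)$. We take for $\Lambda_1$ a large fixed power of $r$.

Let $\Pi$ be the projection of $\ell^2(\ZZ^d)$ on the nodes which are ports. We have proved:

\begin{prop}\label{prog}
There is a periodic real symmetric matrix $J$, supported on pairs of adjacent nodes, such that
$$\mathcal E=\begin{pmatrix}A&U\Psi\Pi\\ \Pi\Psi^*U&J\end{pmatrix}$$
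is invertible and $\|\mathcal E^{-1}\|+\|J\|\leq M^{C_2}$. The exponent $C_2$ does not depend on $N$.
\end{prop}

\subsection{The potential}

Put $\gamma=M^{-2C_2}$ and $\alpha=M^{-7C_2-C_0m}$. We finally fix $N$ so large that $\ell\leq M^N$ and $M^{-N}\leq\alpha^2\gamma$. Let $G=\Pi+\gamma(1-\Pi)$, and define the periodic potential
$$W_2=\alpha U+\cK\big(\alpha^2G^{-1}JG^{-1}\big).$$

Let $\mathcal H$ be the orthogonal complement of $\Ran\Psi$. The operator $A$ preserves the decomposition $L^2=\mathcal H\oplus\Ran\Psi$ up to $O(M^{-N})$, and $U\Psi$ takes its values in $\mathcal H$. So the compression $\mathcal E'$ of $\mathcal E$ to $\mathcal H\oplus\ell^2(\ZZ^d)$ has an inverse of norm at most $2M^{C_2}$.

The map $(v,\xi)\mapsto v+\alpha^{-1}\Psi G\xi$ is an isomorphism from $\mathcal H\oplus\ell^2(\ZZ^d)$ onto $L^2$. We pull back the form of $H_1+W_2$ by this map. Since $\Psi^*U\Psi=0$, its blocks are
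\begin{align*}
(v,v)&:\quad A+O\big(\alpha+\alpha^2\gamma^{-2}M^{C_2}\big),\\
(v,\xi)&:\quad U\Psi\Pi+O\big(\gamma+\alpha\gamma^{-2}M^{C_2}+\alpha^{-1}M^{-N}\big),\\
(\xi,\xi)&:\quad J+O\big(\alpha^{-2}M^{-N}\big).
\end{align*}
This is $\mathcal E'+O(M^{-2C_2})$, which is invertible. Hence $0\notin\Sp(H_0+W_1+W_2)$.

By Proposition \ref{hard}, $\|W_1+W_2\|_{C^m}\to0$ as $M\to\infty$. All the period lattices used have index a power of two in $\Gamma$. Theorem A is proved.

\section{Conclusion}

We deduce Theorem B. For $E\in\RR$, the set of the $V\in LP^m$ with $E\notin\Sp(H_V)$ is open. By Theorem A, it is dense.

Let $(a,b)\subset(0,\infty)$. By \eqref{ids}, the set of the $V$ which have a gap with label in $(a,b)$ is open. To see that it is dense, let $V$ be smooth and periodic. By continuity of $\cN_V$, there is $E$ with $\cN_V(E)\in(a,b)$. Theorem A opens a gap at $E$. By \eqref{ids}, its label is in $(a,b)$ if $\varepsilon$ is small.

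Intersect these sets over all rational $E$, $a$ and $b$. We obtain a dense $G_\delta$ on which the spectrum has empty interior and the labels are dense. A nondecreasing function with dense range has no jump, so the spectrum has no isolated point. We thus have:

\bigskip
\noindent\textbf{Theorem :} \textit{In every dimension $d\geq2$, and in each topology $C^m$ with $0\leq m\leq\infty$, a generic limit-periodic Schr\"odinger operator has Cantor spectrum. The labels of its gaps are dense in the positive part of the gap-labeling group.}

\bigskip
Since $\Gamma$ is arbitrary in Theorem A, the same proof applies to the closure of all smooth periodic potentials, with no restriction on their periods.

We do not claim that every label is attained, nor that the spectrum has measure zero. The periodicity of the initial potential is essential in sections \textbf{3} and \textbf{4}. For a hull on which periodic potentials are not dense, such as that of the pinwheel tiling, one would need another construction of the resonators.

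\appendix
\section{Proof of lemma \ref{reduc}}

Write $\lesssim$ for an inequality which holds up to a power of $|\log h|$. We have $\|Hv\|\lesssim h^2$.

The map $\iota:\varphi\mapsto h^{d/2}u\,\varphi(h\,\cdot)$ is isometric on the functions whose Fourier transform is supported in $|\xi|<\beta/h$. Let $\iota\varphi_0$ be the orthogonal projection of $v$ on their image. In the fiber $k_0+\xi$, this is the projection $P_\xi$ on $e^{i\xi\cdot x}u$. In this fiber,
$$|\xi|^2\|f\|\leq C\|Hf\|,\qquad\|f-P_\xi f\|\leq C\big(\|Hf\|+|\xi|\,\|f\|\big).$$
It follows that $\|\varphi_0\|_{H^2}\lesssim1$ and $\|v_\beta-\iota\varphi_0\|\lesssim h$. Moreover, for every $g\in H^1$,
$$\la v,\iota g\ra=\la\varphi_0,g\ra+O(h\|g\|_{H^1}),$$
as one sees by splitting $g$ at frequency $\beta/h$.

For $g\in H^4$, test the equation of $v$ against $h^{d/2}(T_0+hT_1+h^2T_2)g$. By \eqref{two}, we obtain $|\la v,\iota L_0g\ra|\lesssim h\|g\|_{H^4}$. Hence $\|L_0\varphi_0\|_{H^{-4}}\lesssim h$.

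Let $\varphi=1_{[-1,1]}(L_0)\varphi_0$. The Sobolev norms of order at most $4$ are equivalent, up to powers of $|\log h|$, to the norms defined by $L_0$. Therefore
$$\|L_0\varphi\|\lesssim h,\qquad\|\varphi-\varphi_0\|_{H^{-2}}\lesssim h,\qquad\|\varphi-\varphi_0\|_{H^2}\lesssim1.$$
By interpolation, $\|\varphi-\varphi_0\|\lesssim h^{1/2}$. Since $\iota$ is bounded on $L^2$, the lemma follows.

\end{document}
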